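\documentclass[11pt,leqno]{amsart}
\usepackage{amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{subsection}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
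\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gP}{\mathfrak{P}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Nm}{\mathbf{N}}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\begin{abstract}
Let $F\neq\QQ$ be a totally real field of degree $g$. We study the torsion in the coherent cohomology of the Hilbert modular variety of $F$ when one weight is $1$ and the others grow linearly with a parameter $t$. We prove that the alternating product of the orders of the torsion subgroups is $\exp((c+o(1))t^{g+1})$. The constant $c$ is positive, and is an explicit combination of logarithmic derivatives of Artin $L$-functions at $s=2$. Each prime contributes its own Euler factor. For a real quadratic field this gives the asymptotic size of the group of non-liftable forms of weight $(1,k)$. The local ingredient of the proof is a computation of intersection numbers by means of partial degrees.
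\end{abstract}

\title[Torsion in partial weight one and Artin $L$-functions]{Torsion in the coherent cohomology of Hilbert modular varieties in partial weight one and Artin $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Kassaei, Sasaki and Tian \cite{KST} extended the gluing method of Buzzard and Taylor \cite{BT} to tamely ramified representations of totally real fields, and deduced cases of the strong Artin conjecture. Much has since been proved in characteristic zero. Pilloni and Stroh \cite{PS1} treated all totally odd two-dimensional Artin representations, and proofs of Artin's holomorphy conjecture have recently been announced (see \cite{Liu} and the references there). Far less is known about torsion. When a weight is equal to one there are forms modulo $p^n$ which do not lift to characteristic zero. They carry Galois representations \cite{ERX}, they enter the Calegari--Geraghty method \cite{CG}, and they are the subject of the weight conjecture of Diamond and Sasaki (see \cite{DS}, and \cite{LG} for recent progress). For modular curves, Schaeffer's computations \cite{Sch} suggest that there are very many of them. In partial weight one, by contrast, non-CM forms of characteristic zero are hard to find at all \cite{MS}.

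It is natural to ask how large this torsion is. For the Betti cohomology of arithmetic groups the same question was studied by Bergeron and Venkatesh \cite{BV} as the level grows, and by Marshall, M\"uller and Pfaff \cite{MM,MP} as the weight grows. Those works use analytic torsion, and they need a spectral gap which is not available in weight one. In this paper we answer the question in the weight aspect for all Hilbert modular varieties of dimension at least two, by an algebraic argument.

Let $F$ be a totally real field of degree $g>1$, with Galois closure $E\subset\CC$, and let $\BB$ be the set of embeddings $F\to E$. Fix $N\geq 4$, and put $\Delta=2N\,\mathrm{disc}(F)$ and $R=\cO_E[1/\Delta]$. Let $X/R$ be a toroidal compactification of a connected Hilbert modular scheme of level $\Gamma_1(N)$. It carries line bundles $\omega_\beta$ for $\beta\in\BB$, and $\omega^k=\bigotimes\omega_\beta^{k_\beta}$ for $k\in\ZZ^\BB$. Let $V>0$ be the intersection number of the $g$ bundles $\omega_\beta$ on a fibre of $X$. It is $(4\pi)^{-g}$ times the hyperbolic volume. Fix $\beta_0\in\BB$, and consider weights
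\[
k(t)=\mu+t\lambda,\qquad \mu,\lambda\in\ZZ^\BB,\quad \lambda_{\beta_0}=0,\quad\lambda_\beta>0\ \text{ for }\beta\neq\beta_0 .
\]
Partial weight one is the case $\mu_{\beta_0}=1$. No parity condition is imposed. Our first result gives the torsion at each prime.

\begin{thm}\label{thm:local}
Let $\gP$ be a maximal ideal of $R$ above $p$, with arithmetic Frobenius $\sigma\in\Gal(E/\QQ)$. Put
\[
c_\gP(\beta)=\sum_{m\geq1,\ \sigma^m\beta=\beta_0}p^{-2m},\qquad
\kappa_\gP=\frac V6\Bigl(\prod_{\beta\neq\beta_0}\lambda_\beta\Bigr)\sum_{\beta\neq\beta_0}c_\gP(\beta)\lambda_\beta^2 .
\]
Then
\[
\lim_{t\to\infty}\ t^{-g-1}\sum_{i}(-1)^{i-1}\len_{R_\gP}H^i(X,\omega^{k(t)})_{\tors,\gP}=\kappa_\gP .
\]
\end{thm}

In partial weight one no vanishing theorem such as \cite{LS} excludes torsion at large primes. So Theorem \ref{thm:local} cannot simply be summed over $\gP$. Our main result is that the sum is nevertheless correct. For a finite $R$-module $M$ put $\ell(M)=[E:\QQ]^{-1}\log\#M$. For a character $\chi$ of $G=\Gal(E/\QQ)$ let $L_\Delta(s,\chi)$ be its Artin $L$-function without the Euler factors at $\Delta$.

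\begin{thm}\label{thm:main}
For $\beta\neq\beta_0$ put
\[
c(\beta)=-\frac1{\#G}\sum_{\chi}\Bigl(\sum_{x\in G,\ x\beta=\beta_0}\overline{\chi(x)}\Bigr)\frac{L_\Delta'(2,\chi)}{L_\Delta(2,\chi)},
\]
where $\chi$ runs over the irreducible characters of $G$. Then $c(\beta)>0$, and for $k=k(t)$ and $t\to\infty$ we have
\[
\sum_i(-1)^{i-1}\ell\bigl(H^i(X,\omega^{k})_\tors\bigr)\ \sim\ \frac V6\Bigl(\prod_{\beta\neq\beta_0}k_\beta\Bigr)\sum_{\beta\neq\beta_0}c(\beta)\,k_\beta^2 .
\]
Moreover, for every $\epsilon>0$ there is an integer $P$ such that, for all $i$ and all large $t$, the primes $p>P$ contribute at most $\epsilon t^{g+1}$ to $\ell(H^i(X,\omega^{k})_\tors)$.
\end{thm}

The torsion subgroup of $H^1(X,\omega^k)$ is the group of forms of weight $k$ with coefficients in $E/R$, modulo those which lift to $E$. When $g=2$ it is the only term.

\begin{cor}\label{cor:quadratic}
Let $F$ be real quadratic, with character $\chi$. As $k\to\infty$,
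\[
\ell\bigl(H^1(X,\omega^{(1,k)})_\tors\bigr)\sim\frac{Vk^3}{12}\Bigl(\frac{L_\Delta'(2,\chi)}{L_\Delta(2,\chi)}-\frac{\zeta_\Delta'(2)}{\zeta_\Delta(2)}\Bigr)=\frac{Vk^3}{6}\sum_{\substack{p\nmid\Delta\\ p\ \mathrm{inert}}}\frac{p^2\log p}{p^4-1}.
\]
\end{cor}

The proof has three steps. The bundles $\omega_\beta$ are nef in characteristic zero, but need not be nef modulo a prime which does not split completely (compare \cite{TX,DK}). This is the source of the torsion. The Hodge--Tate map repairs the defect: on a model of full level $p$ it gives vertical divisors $D_\beta$ such that $\omega_\beta(-D_\beta)$ is nef. This construction is due to Andreatta--Iovita--Pilloni, Scholze and Pilloni--Stroh \cite{AIP,Scho,PS2}. In the first step, in \S\S\ref{sec:degrees} and \ref{sec:modified}, we compute the self-intersection of $D_\beta$. Only the generic points of the Goren--Oort divisors matter, and there the computation can be made with the partial degrees used in \cite{GK,KST}. In the second step, in \S\ref{sec:fixed}, we turn these intersection numbers into lengths of cohomology groups, after a small ample twist.

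The third step, in \S\S\ref{sec:small} and \ref{sec:proof}, removes the twist and bounds all large primes at once. The error is the torsion in a Koszul complex of lattices of modular forms, and it divides a determinant of Fourier coefficients. We use Hecke eigenforms of level one to produce enough forms with small integral $q$-expansions, and this makes the determinant negligible.

\begin{rem}
Maillot and R\"ossler \cite{MR} conjecture that arithmetic Chern classes of Hodge bundles are given by logarithmic derivatives of Artin $L$-functions at non-positive integers; see also \cite{Co,BBK}. By the functional equation, the values at $s=2$ which occur here correspond to their values at $s=-1$. We use neither that conjecture nor the arithmetic Riemann--Roch theorem.
\end{rem}

\begin{rem}
The results fall short of what one would most like to know in several respects. They give no new case of the strong Artin conjecture, and say nothing about parallel weight one. For $g>2$ we do not separate the degrees. Finally, the leading term does not depend on $\mu_{\beta_0}$. We show that the torsion at large primes is of lower order, but we do not show that it is non-zero.
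\end{rem}

\subsection{Notation}
We write $\cL=\omega^\lambda$. In \S\S\ref{sec:degrees}--\ref{sec:fixed} we fix $\gP$, $p$ and $\sigma$ as in Theorem \ref{thm:local}. Thus $p$ is odd and unramified in $E$. Let $W=W(\overline{\FF}_p)$ be the completed strict henselization of $R_\gP$, and let $v$ be the valuation with $v(p)=1$. A \emph{rigid point} of a proper $W$-scheme is a point over a finite extension of $W[1/p]$. The orbits of $\sigma$ on $\BB$ are the sets $\BB_\gp$ indexed by the primes $\gp\mid p$ of $F$. When $\gp$ is understood, we write $f=\#\BB_\gp$ and $q=p^f$.

Let $Y$ be a flat projective $W$-scheme of relative dimension $g$. A Cartier divisor $D$ on $Y$ is \emph{vertical} if it is supported on the special fibre. For line bundles $\cM_1,\dots,\cM_g$ we then have an intersection number $(D\cdot\cM_1\cdots\cM_g)$. If $\cM_1=\cO(D')$ with $D'$ vertical, this number is symmetric in $D$ and $D'$ \cite[Theorem 2.4 and \S20.1]{Fu}. If $D=\dv(p)$, it is the intersection number of the $\cM_i$ on the generic fibre.

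\subsection{The Hilbert modular variety}\label{ss:variety}
We refer to \cite{Ra,Ch,Di} for the following facts. The interior of $X$ classifies abelian schemes $A$ with real multiplication by $\cO_F$, a polarization of a fixed type $\ga$, and a $\mu_N$-level structure. The groups $H^i(X,\omega^k)$ do not depend on the cone decompositions. We choose these so that $X$ is smooth and projective over $R$. Its fibres are geometrically connected. Let $\Gamma(1)\subset \mathrm{GL}_2^+(F)$ be the group of level one attached to $\ga$; its determinants are the totally positive units. We take the cone decompositions fine enough that $X_\CC$ maps to a projective toroidal compactification $X_1$ of the complex variety of level $\Gamma(1)$.

We call a line bundle \emph{standard} if it has the form $\omega^k(-Z)$, with $Z$ a divisor supported on the boundary. There is a standard very ample bundle on $X$. By Koecher's principle, a section $s$ of a standard bundle is a Hilbert modular form. It has a $q$-expansion $\sum a_\nu(s)q^\nu$ at the cusp $\infty$, where $\nu$ is zero or a totally positive element of a fixed fractional ideal. For $R'=R$, $\overline\ZZ[1/\Delta]$ or $\Qb$, a section over $\CC$ is defined over $R'$ if and only if all $a_\nu(s)$ lie in $R'$. A form over $\Qb$ has bounded denominators.

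On the special fibre of $X_W$, the partial Hasse invariant $h_\beta$ is a section of $\omega_{\sigma^{-1}\beta}^p\otimes\omega_\beta^{-1}$. Its divisor $Z_\beta$ is smooth and does not meet the boundary, and the $Z_\beta$ cross normally \cite{GO}. The complement of their union is the ordinary locus.

\section{Preliminaries on partial degrees}\label{sec:degrees}

\subsection{Degrees and Hodge heights}
Let $x$ be a rigid point of $X_W$ at which $A$ has good reduction. Let $w_\beta(x)\in[0,1]$ be the truncated valuation of $h_\beta$ at $x$. A \emph{line} in $A[\gp]$ is the schematic closure $H$ of an $\cO_F/\gp$-line in its generic fibre. There are $q+1$ lines. For $\beta\in\BB_\gp$, the partial degree $\deg_\beta H\in[0,1]$ is the valuation of the annihilator of $\omega_{H,\beta}$. We use two results of Goren and Kassaei.

First, by their Key Lemma, in the form stated in \cite[\S5]{KST},
\begin{equation}\label{eq:key}
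w_\beta(x)\geq\min\{p\deg_{\sigma^{-1}\beta}H,\ 1-\deg_\beta H\},
\end{equation}
with equality if the two numbers on the right are different.

Second, suppose that $w_\beta(x)+p\,w_{\sigma^{-1}\beta}(x)<p$ for all $\beta$. By \cite[\S5.3]{GK}, one line in $A[\gp]$ is canonical and the other $q$ are anti-canonical. For all $\beta\in\BB_\gp$ they satisfy, respectively,
\begin{equation}\label{eq:can}
\deg_\beta H=1-w_\beta(x)\qquad\text{and}\qquad\deg_{\sigma^{-1}\beta}H=w_\beta(x)/p .
\end{equation}

\subsection{The Hodge--Tate map}
We identify $A[p]$ with its Cartier dual by a fixed polarization of degree prime to $p$. A point $P$ of $A[p]$ is then a homomorphism $A[p]\to\mu_p$, and we put $\HT(P)=P^*(dT/T)\in\omega_A/p$. This map is $\cO_F$-linear. Its $\beta$-component $\HT_\beta$ factors through the direct factor $A[\gp]$, where $\beta\in\BB_\gp$. For a line $H\subset A[\gp]$ put
\[
u_\beta(H)=\sum_{i\geq0}p^{-i}\deg_{\sigma^i\beta}H,\qquad\varphi_\beta(x)=\min_H u_\beta(H).
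\]
If $A[\gp]$ is ordinary then $\varphi_\beta(x)=0$. We also put $\varphi_\beta(x)=0$ if $x$ specializes to the boundary.

\begin{lemma}\label{lem:HT}
If $P$ generates $H$, the truncated valuation of $\HT_\beta(P)$ is $\min\{1,u_\beta(H)\}$. Moreover $\varphi_\beta(x)\leq1/(p-1)$.
\end{lemma}

\begin{proof}
By \cite[\S1]{Ray}, $H$ has equations $T_{\sigma^{-1}\gamma}^p=y_\gamma T_\gamma$ for $\gamma\in\BB_\gp$, with $v(y_\gamma)=\deg_\gamma H$. Hence
\[
v(T_\beta(P))=\sum_{i\geq1}p^{-i}\deg_{\sigma^i\beta}H .
\]
The dual $H^\vee$ is the Raynaud scheme with the dual coordinates $T_\gamma^*$, and $\deg_\gamma H^\vee=1-\deg_\gamma H$. Regard $P$ as a function on $H^\vee$. Modulo the square of the augmentation ideal it equals $1+\sum T_\gamma(P)T_\gamma^*$. So the Hodge--Tate map of $H$ sends $P$ to $\sum T_\gamma(P)\,dT^*_\gamma\in\omega_{H^\vee}$. The surjection $A[p]\to H^\vee$ induces an injection $\omega_{H^\vee,\beta}\to\omega_{A,\beta}/p$. By comparing lengths, its image is generated by an element of valuation $\deg_\beta H$. This proves the first assertion.

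For odd $p$, the cokernel of the linearized Hodge--Tate map is killed by $p^{1/(p-1)}$ \cite{Fa}. This gives the second assertion.
\end{proof}

Let $\cC\subset X_W$ be a smooth relative curve whose special fibre meets $Z_\beta$ transversally at a point $z$ lying on no other $Z_\gamma$. Trivialize the line bundles near $z$, and lift $h_\beta$ to a function $h$ on a neighbourhood of $z$ in $\cC$. Then $\widehat\cO_{\cC,z}=W[[h]]$. Let $\gp$ be the prime with $\beta\in\BB_\gp$.

\begin{prop}\label{prop:disc}
Let $x$ be a rigid point of $\cC$ specializing to $z$.
\begin{enumerate}
\item If $v(h(x))\leq1/2$, then $\varphi_\beta(x)=v(h(x))/(q-1)$.
\item The sum of $u_\beta(H)$ over the $q+1$ lines $H\subset A[\gp]$ is $p/(p-1)$.
\item We have $\varphi_{\sigma^j\beta}(x)=p^j\varphi_\beta(x)$ for $0\leq j<f$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $w=w_\beta(x)=\min\{1,v(h(x))\}$. All other Hodge heights of $x$ vanish. Put $w^*=1$ if $f>1$, and $w^*=p/(p+1)$ if $f=1$.

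Suppose first that $w<w^*$. Then \eqref{eq:can} applies. The $q$ anti-canonical lines and the canonical line have, respectively,
\begin{equation}\label{eq:u}
u_\beta=\frac{w}{q-1}\qquad\text{and}\qquad u_\beta=\frac p{p-1}-\frac{qw}{q-1}.
\end{equation}
The first number is the smaller one. This proves (1), and also (2) in this case.

Now let $w$ be arbitrary. For $\gamma\in\BB_\gp$ different from $\beta$, \eqref{eq:key} shows that $\deg_{\sigma^{-1}\gamma}H=0$ or $\deg_\gamma H=1$. So for every line $H$ there is $\delta\in[0,1]$ such that
\begin{equation}\label{eq:shape}
(\deg_\beta H,\deg_{\sigma\beta}H,\dots,\deg_{\sigma^{f-1}\beta}H)=(0,\dots,0,\delta,1,\dots,1).
\end{equation}
We claim that $u_\beta(H)<1$ for all $H$ if $w\geq w^*$. If $f=1$, then \eqref{eq:key} forces $\deg_\beta H=1/(p+1)$, and $u_\beta(H)=p/(p^2-1)$. Let $f>1$. If $\deg_\beta H>0$, then $\deg_{\sigma^{-1}\beta}H=1$ by \eqref{eq:shape}, and $w=1-\deg_\beta H<1$ by \eqref{eq:key}. So $w=1$ implies $\deg_\beta H=0$, and then $u_\beta(H)\leq1/(p-1)$. The claim follows.

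Together with \eqref{eq:u}, the claim shows that there is a rational number $\epsilon>0$ such that all $u_\beta(H)$ are less than $1$ on the closed disc $v(h)\geq w^*-\epsilon$. Let $S$ be the coordinate ring of $A[\gp]$ over $W[[h]]$. The value of $\HT_\beta$ on the tautological point lies in $S/p$; lift it to $S$. The non-zero points of $A[\gp]$ form a finite \'etale cover of $\Spec W[[h]][1/p]$. Let $\theta\in W[[h]][1/p]$ be the norm of the lift from this cover. By Lemma \ref{lem:HT}, on the closed disc we have
\[
v(\theta(x))=(q-1)\sum_Hu_\beta(H).
\]
Thus $\theta$ has no zero on the closed disc, and so its valuation there is constant. Evaluating at a point with $v(h)=w^*-\epsilon$ proves (2).

The sequences \eqref{eq:shape} are totally ordered coordinatewise. Hence one line $H$ minimizes all the $u_\gamma$ at once. By (2), it satisfies
\[
u_\beta(H)\leq\frac{p}{(p-1)(q+1)}<\frac p{q-1}.
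\]
The right side is the value of $u_\beta$ on the sequence $(0,\dots,0,1)$. So $\deg_{\sigma^i\beta}H=0$ for $0\leq i<f-1$. Now (3) follows from $u_\gamma=\deg_\gamma+u_{\sigma\gamma}/p$.
\end{proof}

\section{The modified Hodge bundles}\label{sec:modified}

The following construction is that of \cite{Scho} and \cite[\S1]{PS2}. Level $p$ is enough for us, and we recall the proof.

\begin{prop}\label{prop:model}
There are a normal flat projective $W$-scheme $Y$, a morphism $\pi:Y\to X_W$, and effective vertical Cartier divisors $D_\beta\leq\dv(p)$ on $Y$, with the following properties.
\begin{enumerate}
\item On generic fibres, $\pi$ is the finite cover which over the interior classifies the $\cO_F/p$-bases $(P_1,P_2)$ of $A[p]$. We denote its degree by $d$.
\item A local equation of $D_\beta$ has valuation $\varphi_\beta(\pi(y))$ at each rigid point $y$.
\item Put $\omega'_\beta=\pi^*\omega_\beta(-D_\beta)$. On the reduced special fibre of $Y$, the elements $\HT_\beta(P_1)$ and $\HT_\beta(P_2)$ define sections of $\omega'_\beta$ which generate it.
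\end{enumerate}
\end{prop}

\begin{proof}
Let $Y_0$ be the normalization of $X_W$ in the cover described in (1). By normality the $P_i$ extend over the interior of $Y_0$, and give sections $\HT_\beta(P_i)$ of $\omega_\beta/p$ there.

These sections extend to the boundary. Indeed, let $\Spec S$ be an open subset of $Y_0$ with ordinary special fibre, possibly meeting the boundary. The $p$-adic completion $\widehat S$ is normal, by excellence. Over $\widehat S$, the $p$-torsion of the semi-abelian scheme has a finite flat multiplicative part $M$ with $\omega_M=\omega/p$. The $P_i$ restrict to generators of the finite \'etale scheme $M^\vee$ over a dense open subset, and hence over all of $\Spec\widehat S$. Their Hodge--Tate images give the extension, and they generate $\omega_\beta/p$ over $\Spec S$.

Let $\cI_\beta$ be the ideal of $\cO_{Y_0}$ generated by $p$ and by local lifts of the two sections. Let $Y$ be the normalized blow-up of $\prod_\beta\cI_\beta$, and let $D_\beta$ be the divisor defined by $\cI_\beta$. Lemma \ref{lem:HT} gives (2). If $e$ is a local equation of $D_\beta$, then $p/e$ has positive valuation at every rigid point, because $\varphi_\beta\leq1/2$. So $p/e$ vanishes on the reduced special fibre. This proves (3).
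\end{proof}

We omit $\pi^*$ from the notation. By (3), $\omega'_\beta$ is pulled back from $\cO(1)$ by a map from the reduced special fibre to $\mathbb P^1$. So it is nef on the special fibre, and
\begin{equation}\label{eq:square}
(D\cdot\omega'_\beta\cdot\omega'_\beta\cdot\cM_1\cdots\cM_{g-2})=0
\end{equation}
for all vertical $D$ and all $\cM_i$. Specializing curves, and taking $D=\dv(p)$, we recover two familiar facts. On the generic fibre of $X$ each $\omega_\beta$ is nef, and every intersection number which contains some $\omega_\beta$ twice is zero. In particular $\cL$ is nef on the generic fibre, and $(\cL^g)=0$.

\begin{prop}\label{prop:self}
Let $\gamma\in\BB_\gp$, and let $\cM_1,\dots,\cM_{g-1}$ be line bundles on $X_W$. Then
\[
-\frac1d(D_\gamma\cdot D_\gamma\cdot\cM_1\cdots\cM_{g-1})=\frac{p}{(p-1)(q^2-1)}\sum_{j=0}^{f-1}p^{2j}\,(Z_{\sigma^{-j}\gamma}\cdot\cM_1\cdots\cM_{g-1}).
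\]
\end{prop}

\begin{proof}
By multilinearity we may assume that the $\cM_i$ are very ample. Choose sections of them with general reductions. They cut out a smooth relative curve $\cC$ whose special fibre meets $\bigcup Z_\beta$ transversally at smooth points. We may also assume that the special fibre of $\pi^{-1}(\cC)$ has dimension one. The pull-back of $\cC$ is then a sum of horizontal integral surfaces, of total degree $d$ over $\cC$. So it is enough to prove the following. Let $S$ be a normal integral surface, flat and projective over $W$, with a map to $Y$ which makes it generically finite of degree $m$ over $\cC$. Then on $S$
\[
-(D_\gamma\cdot D_\gamma)=\frac{mp}{(p-1)(q^2-1)}\sum_{j=0}^{f-1}p^{2j}\,\#(\cC\cap Z_{\sigma^{-j}\gamma}).
\]

Write $\dv(p)=\sum m_\Gamma\Gamma$ on $S$. The multiplicity of $D_\gamma$ along $\Gamma$ is $m_\Gamma\varphi_\gamma(\Gamma)$, where $\varphi_\gamma(\Gamma)$ is the value of $\varphi_\gamma$ at any rigid point specializing to a general point of $\Gamma$. So $D_\gamma$ lies over the points $z\in\cC\cap Z_\beta$ with $\beta\in\BB_\gp$. Fix such $z$ and $\beta$, and let $D_z$ be the part of $D_\beta$ over $z$. If $\gamma=\sigma^j\beta$ with $0\leq j<f$, then the part of $D_\gamma$ over $z$ is $p^jD_z$, by Proposition \ref{prop:disc}(3). It remains to show that
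\begin{equation}\label{eq:Dz}
-(D_z\cdot D_z)=\varphi_0\cdot\frac m{q-1},\qquad\text{where }\ \varphi_0=\frac p{(p-1)(q+1)}.
\end{equation}

Let $\Gamma$ lie over $z$. Then $(D_z\cdot\Gamma)=-\deg(\omega'_\beta|_\Gamma)$. Suppose that this is not zero. Then the ratio of $\HT_\beta(P_1)$ and $\HT_\beta(P_2)$ is not constant on $\Gamma$. So at a general point of $\Gamma$ no non-trivial $\FF_q$-linear combination of these two sections vanishes. By Lemma \ref{lem:HT}, all $q+1$ lines then have $u_\beta(H)=\varphi_\beta(\Gamma)$. Proposition \ref{prop:disc}(2) gives $\varphi_\beta(\Gamma)=\varphi_0$.

Let $\Phi=\sum m_\Gamma\Gamma$, the sum being over the components which dominate the special fibre of $\cC$. Since $(D_z\cdot\dv(p))=0$, we obtain
\[
(D_z\cdot D_z)=\varphi_0\sum_{\Gamma\text{ over }z}m_\Gamma(D_z\cdot\Gamma)=-\varphi_0\,(D_z\cdot\Phi).
\]

We may replace $S$ by a normalized blow-up. So assume that the ideal $(p,h^2)$, cosupported at $z$, defines a Cartier divisor $J$ on $S$. On each component of $\Phi$ it restricts to the pull-back of $2[z]$. Hence $(J\cdot\Phi)=2m$. By Proposition \ref{prop:disc}(1), the divisor $2(q-1)D_z-J$ is supported on the components over $z$ on which $v(h)>1/2$. Above a neighbourhood of $z$, the pair $(p:h^2)$ defines a morphism to $\mathbb P^1$. It sends those components to $(1:0)$, and it sends $\Phi$ to $(0:1)$. So they do not meet $\Phi$. Therefore $2(q-1)(D_z\cdot\Phi)=2m$, which proves \eqref{eq:Dz}.
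\end{proof}

\begin{cor}\label{cor:energy}
Put $D=\sum\lambda_\beta D_\beta$ and $\cL'=\cL(-D)$. Then
\[
\sum_{i=0}^g(D\cdot\cL^i\cdot\cL'^{\,g-i})=-d\,(g+1)!\,\kappa_\gP .
\]
\end{cor}

\begin{proof}
For $\gamma_0,\dots,\gamma_g\in\BB-\{\beta_0\}$ put
\[
\langle\gamma_0,\dots,\gamma_g\rangle=\sum_{i=0}^g(\omega_{\gamma_0}\cdots\omega_{\gamma_{i-1}}\cdot D_{\gamma_i}\cdot\omega'_{\gamma_{i+1}}\cdots\omega'_{\gamma_g}).
\]
The left side of the statement is the sum of the $\lambda_{\gamma_0}\cdots\lambda_{\gamma_g}\langle\gamma_0,\dots,\gamma_g\rangle$. The symbol is symmetric, because
\[
D_a\,\omega'_b+\omega_aD_b=D_a\,\omega_b+\omega_aD_b-D_aD_b .
\]
Some index $\gamma$ is repeated, and we put it in the last two places. By \eqref{eq:square}, only the last two terms of the sum remain. With $M=\omega_{\gamma_0}\cdots\omega_{\gamma_{g-2}}$, they add up to
\[
2(D_\gamma\cdot\omega_\gamma\cdot M)-(D_\gamma\cdot D_\gamma\cdot M).
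\]
The first number is zero, since $\pi(D_\gamma)\subset\bigcup Z_\beta$ has dimension less than $g$.

We compute the second by Proposition \ref{prop:self}. The class of $Z_\beta$ is $p\,\omega_{\sigma^{-1}\beta}-\omega_\beta$. So $(Z_\beta\cdot M)=0$ unless $\gamma_0,\dots,\gamma_{g-2}$ are the $g-1$ distinct elements of $\BB-\{\beta_0\}$. In that case $(Z_\beta\cdot M)$ is $V$ times the coefficient of $\omega_{\beta_0}$ in this class. The symbol therefore vanishes unless $\gamma=\sigma^j\beta_0$ with $0<j<f$, and then it equals
\[
dV\,\frac{p\,(p^{2j-1}-p^{2j})}{(p-1)(q^2-1)}=-dV\frac{p^{2j}}{q^2-1}=-dV\,c_\gP(\gamma).
\]
The multiset which contains $\gamma$ three times, and each other element of $\BB-\{\beta_0\}$ once, has $(g+1)!/6$ orderings. The formula follows.
\end{proof}

\section{Torsion at a fixed prime}\label{sec:fixed}

For a coherent sheaf $\cF$ on a projective $W$-scheme, put
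\[
\tau(\cF)=\sum_{i\geq1}(-1)^{i-1}\len_WH^i(\cF)_\tors .
\]
In this section $n\to\infty$, and the constants implied by $O(\cdot)$ may depend on everything except $n$.

\begin{lemma}\label{lem:bounds}
Let $\cF$ be a coherent sheaf on a projective $W$-scheme $Y'$, and let $\cB$ be a line bundle which is ample on the generic fibre. Suppose that the support of $\cF$ meets the special fibre in dimension at most $e$.
\begin{enumerate}
\item For $i\geq1$ and large $n$, the module $H^i(\cF\otimes\cB^n)$ is killed by $p^{O(n)}$.
\item For all $i$ it has $O(n^e)$ generators. If $i\geq1$ and $\cB$ is nef on the special fibre, it has $O(n^{e-1})$ generators.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Replacing $\cB$ by a power, and $\cF$ by finitely many twists, we may assume that sections $s_0,\dots,s_r$ of $\cB$ generate it on the generic fibre. Their base ideal $\cI$ contains some $p^c$. The sum $\bigoplus_n\cI^n\cF\otimes\cB^n$ is a coherent sheaf on $Y'\times\mathbb A^{r+1}$. Hence $\bigoplus_nH^i(\cI^n\cF\otimes\cB^n)$ is a finitely generated module over a polynomial ring over $W$. In large degrees it is $p$-power torsion, by Serre vanishing on the generic fibre. So in large degrees it is killed by a fixed power of $p$. Finally, multiplication by $p^{cn}$ on $\cF\otimes\cB^n$ factors through $\cI^n\cF\otimes\cB^n$.

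(2) The number of generators is at most
\[
h^i(\cF/p\cF\otimes\cB^n)+h^{i+1}(\cF[p]\otimes\cB^n).
\]
Now apply \cite[VI.2.15]{Ko} on the special fibre.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $\cM$ and $\cB$ be line bundles on $X_W$, with $\cB$ ample on the generic fibre. Then
\[
\tau(\pi^*(\cM\otimes\cB^n))=d\,\tau(\cM\otimes\cB^n)+O(n^g).
\]
\end{lemma}

\begin{proof}
The sheaves $R^i\pi_*\cO_Y$ with $i>0$ are supported on the special fibre. So they contribute $O(n^g)$ to all lengths in the Leray spectral sequence. It remains to compare $\pi_*\cO_Y$ with $\cO_X^d$.

Both sheaves are free of rank $d$ at the generic point $\xi$ of the special fibre. If $\cN^{-1}$ is sufficiently ample, then $\cN^{\oplus d}$ embeds in each of them by a map which is an isomorphism at $\xi$. Let $\cF'\subset\cF$ be either inclusion, twisted by $\cM$, and let $\cQ$ be the quotient. For $i\geq1$, consider the kernel and cokernel of
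\[
H^i(\cF'\otimes\cB^n)\to H^i(\cF\otimes\cB^n).
\]
They are subquotients of the cohomology of $\cQ\otimes\cB^n$, so they have $O(n^{g-1})$ generators. They are also killed by $p^{O(n)}$. Hence they have length $O(n^g)$.
\end{proof}

\begin{prop}\label{prop:ample}
Let $\cA$ be an ample line bundle on $X_W$. There is a constant $C$, depending on $\gP$, $\lambda$ and $\cA$, such that for every $K\geq1$ and every line bundle $\cM$ on $X_W$,
\[
\limsup_{n\to\infty}\ \Bigl|\frac{\tau(\cM\otimes(\cL^K\otimes\cA)^n)}{(nK)^{g+1}}-\kappa_\gP\Bigr|\leq\frac CK .
\]
\end{prop}

\begin{proof}
Put $\cB=\cL^K\otimes\cA$, which is ample on the generic fibre. By Lemma \ref{lem:cover} we may compute on $Y$ and divide by $d$. Put $\cB'=\cB(-KD)=\cL'^K\otimes\cA$. This bundle is nef on the special fibre of $Y$ and ample on its generic fibre. By Lemma \ref{lem:bounds}, the higher cohomology of $\cM\otimes\cB'^n$ has length $O(n^g)$.

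Let $\cQ_n$ be the cokernel of $\cM\otimes\cB'^n\to\cM\otimes\cB^n$. The long exact sequence gives, on $Y$,
\[
\tau(\cM\otimes\cB^n)=\len\frac{H^0(\cM\otimes\cB^n)}{H^0(\cM\otimes\cB'^n)}-\chi(\cQ_n)+O(n^g),
\]
where $\chi$ is the alternating sum of lengths.

The quotient is killed by $p^{nK\sum\lambda_\beta}$, because $D_\beta\leq\dv(p)$. The rank of its numerator is $(\cB^g)n^g/g!+O(n^{g-1})$. Since $(\cL^g)=0$, we have $(\cB^g)\leq CK^{g-1}$. So the first term is at most $C(nK)^{g+1}/K+O(n^g)$.

The sheaf $\cQ_n$ is filtered by the sheaves $\cM\otimes\cB^n(-mD)|_D$ with $0\leq m<nK$. Their Euler characteristics are given by a polynomial in $(n,m)$ whose part of degree $g$ is $(D\cdot(n\cB-mD)^g)/g!$. Hence
\[
\chi(\cQ_n)=\frac{(nK)^{g+1}}{g!}\int_0^1\Bigl(D\cdot\bigl(\cL+\tfrac1K\cA-xD\bigr)^g\Bigr)\,dx+O(n^g).
\]
Omitting $\cA/K$ changes the integral by at most $C/K$. Since $\cL-xD=(1-x)\cL+x\cL'$, what remains is
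\[
\frac1{g+1}\sum_{i=0}^g(D\cdot\cL^i\cdot\cL'^{\,g-i}).
\]
By Corollary \ref{cor:energy} this is $-d\,g!\,\kappa_\gP$, and the proposition follows.
\end{proof}

\section{Hilbert modular forms of small size}\label{sec:small}

We return to $X$ over $R$. From now on, $C$ denotes positive constants which may depend on $X$, $\lambda$ and $\mu$, but not on $K$ or $t$.

\begin{defn}
A Hilbert modular form $s$ over $\Qb$ is \emph{integral} if all $a_\nu(s)$ are algebraic integers. Its \emph{size} is
\[
\|s\|=\max_{\iota\in\Gal(\Qb/\QQ)}\ \sum_\nu|\iota(a_\nu(s))|\,e^{-\Tr\nu}.
\]
\end{defn}

The size is finite, because the finitely many conjugates of the $q$-expansion are again $q$-expansions of modular forms. Clearly $\|ss'\|\leq\|s\|\,\|s'\|$.

\begin{lemma}\label{lem:sturm}
If $s$ is a non-zero form of weight $k$, then $a_\nu(s)\neq0$ for some $\nu$ with $\Tr\nu\leq C\max_\beta|k_\beta|$.
\end{lemma}

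\begin{proof}
Fix a boundary divisor $\partial$ of $X_\CC$ at the cusp $\infty$, and an ample bundle $\cN$. The order $m$ of $s$ along $\partial$ is the minimum of $\Tr(\nu\xi)$ over the $\nu$ with $a_\nu(s)\neq0$, for a fixed totally positive $\xi$. We have $m(\partial\cdot\cN^{g-1})\leq(\omega^k\cdot\cN^{g-1})$, and $\Tr\nu\leq C\Tr(\nu\xi)$.
\end{proof}

\begin{prop}\label{prop:small}
There are a standard very ample bundle $\cA$ on $X$ and an even integer $m_0>0$ with the following property. For every positive multiple $K$ of $m_0$, the bundle $\cL^K\otimes\cA$ on $X_{\Qb}$ is generated by integral forms of size at most $K^{CK}$.
\end{prop}

\begin{proof}
The variety $X_1$ of \ref{ss:variety} is a finite quotient of a toroidal compactification of neat level. So there is an even $m_0$ such that each $\omega_\beta^{m_0}$ descends to $X_1$. The descent of $\cL^{m_0}$ is nef. Choose an ample bundle $\cA_1=\omega^{(b,\dots,b)}(-Z_1)$ on $X_1$, where $b$ is a positive multiple of $m_0$, and $Z_1$ is effective with support the whole boundary. We use Fujita's vanishing theorem and Castelnuovo--Mumford regularity \cite[Theorems 1.4.35 and 1.8.5]{La}. After replacing $\cA_1$ by a power, they show that $\cL^K\otimes\cA_1$ is globally generated on $X_1$ for all $K$ divisible by $m_0$.

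Put $w=K\lambda+(b,\dots,b)$, an even weight. The sections of $\cL^K\otimes\cA_1$ on $X_1$ are the cusp forms of weight $w$ for $\Gamma(1)$ which vanish along $Z_1$. There are finitely many boundary divisors. Vanishing to a given order along one of them means that finitely many Fourier coefficients at the corresponding cusp are zero. So the sections are the cusp forms for which $r_0$ specified Fourier coefficients vanish, and this list of coefficients does not depend on $K$.

The cusp forms of weight $w$ for $\Gamma(1)$ are spanned by the classical forms $s_\Pi$ attached to the cuspidal automorphic representations $\Pi$ of $\mathrm{GL}_2(\mathbb A_F)$ of weight $w$, conductor one, and central character of finite order \cite[\S2]{Sh}. Let $\Lambda_\Pi(\gm)$ be the Hecke eigenvalues in the unitary normalization. By the Iwasawa decomposition, the Fourier expansion of $s_\Pi$ at every cusp is given by the spherical Whittaker function. Thus the $\nu$-th coefficient at a cusp is a root of unity times
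\begin{equation}\label{eq:coeff}
\alpha\,\Lambda_\Pi(\nu\gb^{-1})\prod_\beta\beta(\nu)^{(w_\beta-1)/2},\qquad\nu\in\gb,\quad\nu\gg0 .
\end{equation}
Here the algebraic number $\alpha$ and the fractional ideal $\gb$ depend only on the cusp.

We need two facts about the eigenvalues. First, the fractional ideal $\Lambda_\Pi(\gm)\prod_\beta\beta(\gm)^{(w_\beta-1)/2}$ of $\overline\ZZ$ is integral. This is the integrality of Hida's normalized operators $T_0(\gm)$ \cite[Theorem 4.11]{Hi}. Second, each conjugate of $\Lambda_\Pi(\gm)$ is $\pm\Lambda_{\Pi'}(\gm)$ for some $\Pi'$ of permuted weight \cite[Proposition 2.6]{Sh}. So it has absolute value at most $(\Nm\gm)^2$, by the trivial bound.

It follows that there is a fixed integer $c$ such that $c^K$ times \eqref{eq:coeff} is an algebraic integer whose conjugates are at most $(C\Tr\nu)^{CK}$ in absolute value. Summing over $\nu$, we find that $c^Ks_\Pi$ is integral, of size at most $K^{CK}$.

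By Cramer's rule, the common kernel of the $r_0$ coefficients is spanned by linear combinations of at most $r_0+1$ of the forms $c^Ks_\Pi$. The multipliers are minors of order at most $r_0$ in those coefficients. They are algebraic integers whose conjugates are at most $C^K$. So $\cL^K\otimes\cA_1$ is generated by integral forms of size at most $K^{CK}$. The same holds for its pull-back to $X_{\Qb}$.

Finally, take a standard very ample $\cA$ on $X$ such that $\cA\otimes\cA_1^{-1}$ is globally generated on $X_{\Qb}$. Multiply the forms just found by a fixed finite set of integral forms generating $\cA\otimes\cA_1^{-1}$.
\end{proof}

\subsection{A Koszul complex}\label{ss:koszul}
Fix $\cA$ and $m_0$ as in Proposition \ref{prop:small}. Fix sections $s_0,\dots,s_r$ which generate $\cA$ over $R$. After multiplying by a power of $\Delta$, we may assume that they are integral forms. Let $K$ be a positive multiple of $m_0$, and write $t=nK+t_0$ with $0\leq t_0<K$. For $1\leq j\leq r+1$ put
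\begin{equation}\label{eq:Fj}
\cF_j=\omega^{k(t)}\otimes\cA^{jn}=(\omega^\mu\otimes\cL^{t_0})\otimes(\cL^K\otimes\cA^j)^n .
\end{equation}
The Koszul complex of $s_0^n,\dots,s_r^n$ gives an exact sequence
\begin{equation}\label{eq:koszul}
0\to\omega^{k(t)}\to\cF_1^{\oplus\binom{r+1}1}\to\cF_2^{\oplus\binom{r+1}2}\to\dots\to\cF_{r+1}\to0 .
\end{equation}
Let $M^\bullet$ be the complex of global sections of this resolution, so that $M^{j-1}=H^0(X,\cF_j)^{\oplus\binom{r+1}j}$. Its terms are finite projective $R$-modules.

\begin{prop}\label{prop:koszul}
For fixed $K$, all $i$, and all sufficiently large $t$,
\[
\ell\bigl(H^i(M^\bullet)_\tors\bigr)\leq C\,\frac{\log K}K\,t^{g+1}.
\]
\end{prop}

\begin{proof}
The bundle $\cL^K\otimes\cA^j$ on $X_{\Qb}$ is generated by finitely many integral forms of size at most $K^{CK}$. For fixed $t_0$ and $j$, the sum over $n$ of the spaces $H^0(X_{\Qb},\cF_j)$ is a finitely generated module over the polynomial ring on these forms. Choose generators which are integral forms. We conclude that, for large $t$, the space $H^0(X_{\Qb},\cF_j)$ is spanned by integral forms of size at most $K^{Ct}$. Also, since $(\cL^g)=0$, we have for large $t$
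\[
\rank M^{j-1}\leq Cn^gK^{g-1}\leq Ct^g/K .
\]

Let $B\subset M^i$ be the image of the differential $\partial:M^{i-1}\to M^i$. Let $\rho$ be its rank and $B'$ its saturation in $M^i$. Then $H^i(M^\bullet)_\tors=B'/B$. Let $\mathfrak f\subset R$ be the ideal such that $\bigwedge^\rho B=\mathfrak f\bigwedge^\rho B'$. Then $\#(B'/B)=\#(R/\mathfrak f)$.

From the spanning sets above, choose $x_1,\dots,x_\rho\in M^{i-1}\otimes_R\overline\ZZ[1/\Delta]$ whose images under $\partial$ are linearly independent. The components of the $\partial x_a$ are integral forms of size at most $K^{Ct}$, and their weights are at most $Ct$. Consider the $R$-linear maps $M^i\to R$ which take the coefficient $a_\nu$ of one component, where $\Tr\nu\leq Ct$. By Lemma \ref{lem:sturm} we can choose $\rho$ of them, say $l_1,\dots,l_\rho$, such that
\[
\delta=\det\bigl(l_b(\partial x_a)\bigr)\neq0 .
\]
The number $\delta$ is an algebraic integer, and it lies in $\mathfrak f\,\overline\ZZ[1/\Delta]$. Each of its conjugates has absolute value at most $\rho!\,(e^{Ct}K^{Ct})^\rho$. Taking norms gives
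\[
\ell(B'/B)\leq\rho\,(\log\rho+Ct\log K).
\]
Since $\rho\leq Ct^g/K$, the proposition follows.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We keep the notation of \ref{ss:koszul}. The resolution \eqref{eq:koszul} gives a distinguished triangle
\[
M^\bullet\to R\Gamma(X,\omega^{k(t)})\to T\to{} .
\]
The cohomology of $T$ is the abutment of a spectral sequence whose terms are the modules $H^i(X,\cF_j)^{\oplus\binom{r+1}j}$ with $i\geq1$, placed in total degree $i+j-1$.

\begin{proof}[Proof of Theorem \ref{thm:local}]
We tensor with $W$, which does not change lengths at $\gP$. Fix $K$. By \eqref{eq:Fj} and Lemma \ref{lem:bounds}, for large $t$ the modules $H^i(T)$ have finite length and are killed by $p^{O(t)}$. Moreover
\[
\sum_i(-1)^{i-1}\len H^i(T)=\sum_{j=1}^{r+1}(-1)^{j-1}\binom{r+1}j\tau(\cF_j).
\]
The coefficients on the right add up to $1$. Apply Proposition \ref{prop:ample} to the bundles $\cA^j$. It shows that, for large $t$, the right side differs from $\kappa_\gP t^{g+1}$ by at most $C_\gP t^{g+1}/K$, where $C_\gP$ does not depend on $K$.

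Write $H^i=H^i(X_W,\omega^{k(t)})$, and let $\alpha_i:H^i(M^\bullet)\to H^i$ be the natural map. Let $\overline\alpha_i$ be the induced map on torsion-free quotients. We have
\[
\len H^i(T)=\len\coker\alpha_i+\len\ker\alpha_{i+1}
\]
and
\[
\len\coker\alpha_i-\len\ker\alpha_i=\len H^i_\tors-\len H^i(M^\bullet)_\tors+\len\coker\overline\alpha_i .
\]
The rank of $H^i$ is $O(t^{g-1})$. For $i\geq1$ this holds because $\cL$ is nef on the generic fibre. For $i=0$ it then follows from Riemann--Roch and $(\cL^g)=0$. The module $\coker\overline\alpha_i$ is a subquotient of $H^i(T)$, so it is killed by $p^{O(t)}$. Hence it has length $O(t^g)$.

Taking alternating sums and using Proposition \ref{prop:koszul}, we get
\[
\limsup_{t\to\infty}\ \bigl|t^{-g-1}\tau(\omega^{k(t)})-\kappa_\gP\bigr|\leq\frac{C_\gP+C\log K}K .
\]
The left side does not depend on $K$. Letting $K\to\infty$ proves the theorem.
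\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with the last assertion. Choose $K$ such that the bound in Proposition \ref{prop:koszul} is at most $\epsilon t^{g+1}$. The bundles $\cL^K\otimes\cA^j$, for $1\leq j\leq r+1$, are ample on the generic fibre. So they are ample over $R[1/P!]$ for some $P$. By \eqref{eq:Fj} and Serre vanishing, $T$ is acyclic over $R[1/P!]$ for large $t$. Thus $H^i(X,\omega^{k(t)})$ and $H^i(M^\bullet)$ have the same torsion at all $p>P$, and the assertion follows from Proposition \ref{prop:koszul}.

We have $\kappa_\gP=O(p^{-2})$. Applying Theorem \ref{thm:local} to the finitely many primes $p\leq P$, and then letting $\epsilon\to0$ and $P\to\infty$, we obtain
\[
\lim_{t\to\infty}t^{-g-1}\sum_i(-1)^{i-1}\ell\bigl(H^i(X,\omega^{k(t)})_\tors\bigr)=\frac1{\#G}\sum_\gP\kappa_\gP\log\Nm\gP .
\]

It remains to identify this sum. For $\beta\neq\beta_0$ consider the class function
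\[
\theta_\beta(x)=\frac1{\#G}\,\#\{y\in G:\ yxy^{-1}\beta=\beta_0\}.
\]
As $\gP$ runs over the primes above $p$, its Frobenius runs uniformly over a conjugacy class $\mathrm{Fr}_p$. Also $\sum_{\gP\mid p}\log\Nm\gP=\#G\cdot\log p$. Therefore
\[
\frac1{\#G}\sum_\gP c_\gP(\beta)\log\Nm\gP=\sum_{p\nmid\Delta}\ \sum_{m\geq1}\theta_\beta(\mathrm{Fr}_p^m)\,\frac{\log p}{p^{2m}}.
\]
The coefficient of an irreducible character $\chi$ in $\theta_\beta$ is $(\#G)^{-1}\sum_{x\beta=\beta_0}\overline{\chi(x)}$. With $\chi$ in place of $\theta_\beta$, the double sum is $-L'_\Delta(2,\chi)/L_\Delta(2,\chi)$. So the right side equals $c(\beta)$. It is positive by Chebotarev's theorem, because $G$ acts transitively on $\BB$. This gives the asymptotic formula.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quadratic}]
Take $\mu=(1,0)$ and $\lambda=(0,1)$. We have $(\cL\cdot\cA)>0$, because $\cL$ is nef on the generic fibre and $(\cL\cdot\omega_{\beta_0})=V>0$. So for large $k$ the bundle $\Omega^2_{X/R}\otimes\omega^{-(1,k)}$ has negative degree with respect to $\cA$ on every fibre. By Serre duality and base change, $H^2(X,\omega^{(1,k)})=0$. Since $H^0$ is torsion-free, only $H^1$ contributes to Theorem \ref{thm:main}. Finally $\theta_\beta=(1-\chi)/2$, which gives the two stated expressions for the constant.
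\end{proof}

\end{document}
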